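\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setenumerate{leftmargin=*,label=\textup{(\arabic*)}}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}\newcommand{\CC}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}\newcommand{\s}{\mathfrak{s}}
\newcommand{\so}{\mathfrak{s}_{\bar0}}\newcommand{\fa}{\mathfrak{a}}
\newcommand{\osp}{\mathfrak{osp}}\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\V}{\mathsf{V}}\newcommand{\LL}{\mathsf{L}}\newcommand{\N}{\mathsf{N}}
\newcommand{\U}{\mathsf{U}}\newcommand{\I}{\mathsf{I}}\newcommand{\J}{\mathsf{J}}
\newcommand{\Weyl}{\mathcal{V}}\newcommand{\Irr}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}\newcommand{\E}{\mathcal{E}}
\newcommand{\hW}{\widehat{W}}\newcommand{\hx}{\hat\xi}
\newcommand{\hz}{\hat\zeta}\newcommand{\core}{\rho_\natural}
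\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}

\begin{document}

\title[]{Simple affine vertex operator superalgebras at non-critical level and their modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the maximal ideal of the universal affine vertex operator superalgebra of a basic classical Lie superalgebra at every non-critical level, admissible or not. It is generated by an ideal of the affine vertex operator algebra of a semisimple subalgebra of the even part, namely by the annihilator of one explicit simple highest weight module. In both the Neveu-Schwarz and Ramond sectors, a smooth module therefore descends to the simple quotient if and only if this annihilator acts trivially on it. The proof has two steps. A maximum principle for the degrees of characters shows that every subquotient of the vacuum module is visible in a block consisting of copies of a single Weyl module. Translation functors then show that the relevant quotient of this Weyl module is simple.
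\end{abstract}

\maketitle

\section{Introduction}

The basic classical Lie superalgebras are $\sll(m|n)$ with $m\ne n$, $\mathfrak{psl}(n|n)$, $\osp(m|2n)$, $D(2,1;a)$, $F(4)$ and $G(3)$. Let $\g$ be one of these, with non-zero odd part. The modules over its universal affine vertex operator superalgebra $\V^k(\g)$ are the smooth level $k$ modules over the affinisation $\widehat\g$. This article determines, at every non-critical level, which of them are modules over the simple quotient $\LL_k(\g)$, by reducing the question to an ordinary affine Lie algebra.

Fix a non-degenerate even invariant form on $\g$. Let $2h^\vee$ be the eigenvalue of the Casimir operator on $\g$ and assume that $\kappa=k+h^\vee$ is non-zero. The answer involves the following data.
\begin{enumerate}
\item Let $\s\subset\g$ be the subalgebra generated by the root spaces $\g_\alpha$ with $(\alpha,\alpha)/\kappa\in\QQ_{>0}$. It is zero, a semisimple Lie algebra or a copy of $\osp(1|2n)$. Its even part $\so$ is an ideal of $\g_{\bar0}$.
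\item An \emph{isotropic set} is a linearly independent set of mutually orthogonal isotropic roots. Fix a maximal one, $S_0$. The roots of $\s$ orthogonal to $S_0$ form a root system, and $\core$ denotes its Weyl vector. If this root system is empty, then $\core=0$.
\item If $\core=0$, put $\nu=0$. Otherwise, take a small generic vector $y\in\RR S_0$, call a root $\alpha$ of $\s$ positive if $(\alpha,\core+y)/\kappa>0$, and put
\begin{equation}\label{eq:nu}
\nu=\sum_{\beta\ \mathrm{isotropic}}\max\Bigl\{0,\Bigl\lceil\frac{(\beta,\core+y)}{\kappa}\Bigr\rceil-1\Bigr\}\,\beta .
\end{equation}
Let $\Irr_\nu$ be the simple level $k$ module over $\widehat\s$ whose highest weight is the restriction of $\nu$ to $\s$.
\end{enumerate}
If $\s=0$, then $\V^k(\g)$ is simple, by Gorelik and Kac \cite{GK07} and Hoyt and Reif \cite{HR}. Our main result covers all other non-critical levels.

\begin{thm*}
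Let $k\neq-h^\vee$ and $\s\ne0$, and let $\I_k\subset\V^k(\so)$ be the annihilator of $\Irr_\nu$.
\begin{enumerate}
\item The maximal ideal of $\V^k(\g)$ meets $\V^k(\so)$ in $\I_k$ and is generated by $\I_k$.
\item In both the Neveu-Schwarz and the Ramond sector, a smooth level $k$ module over $\widehat\g$ is a module over $\LL_k(\g)$ if and only if its restriction to $\widehat{\s}_{\bar0}$ is annihilated by $\I_k$.
\end{enumerate}
\end{thm*}

For $\g=\osp(1|2)$ at admissible level, Wood \cite{Wood} classified the simple relaxed highest weight modules and raised the question of higher ranks. For Lie algebras at admissible level, the simple highest weight modules were conjectured by Adamovi\'c and Milas \cite{AM} and determined by Arakawa \cite{Ara}. Gorelik and Serganova extended Arakawa's theorem to $\osp(1|2n)$ \cite{GSsnow}. They also proved that, at non-negative integer levels, the $\LL_k(\g)$ modules are those which are integrable over the larger factor of the even part \cite{GSint,GSds}. This last result is the prototype of the theorem above. Gorelik and Kac \cite{GK25} settled the boundary admissible levels for $\g\neq D(2,1;a)$; see also Li and Wang \cite{LW1,LW2}. All of these results require admissibility, which plays no role here.

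The theorem leaves two things open. It says nothing about the critical level. It also does not list the modules over the affine Lie algebra $\widehat{\s}_{\bar0}$ that $\I_k$ annihilates. At admissible levels Arakawa's theorem does this. At the other levels it is a problem about Lie algebras alone, related to the conjectures of Shan, Yan and Zhao \cite{SYZ1,SYZ2} and to the work on generators in \cite{ArMo,MaxA,Max}.

\smallskip

The usual approach to such a classification is to compute the image of a singular vector in a Zhu algebra. We use no singular vector formulae. Instead, we attach a piecewise linear degree function to the character of each subquotient of $\V^k(\g)$. The Casimir operator imposes a heat equation on the character, and taking residues along isotropic roots turns this equation into a maximum principle. It forces the subquotient to be non-zero in a very special block of $\widehat\s$ modules, where the theorem becomes a statement about one Weyl module.

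Several ingredients are adapted from elsewhere. The residues are the character level counterpart of the Duflo-Serganova functor \cite{DS}, and similar conditions along isotropic hyperplanes occur in the work of Sergeev and Veselov \cite{SV}. The translation functors are Jantzen's \cite{Jan}, in the affine form used by Kashiwara and Tanisaki \cite{KT}. The self-duality argument in Proposition~\ref{prop:weyl} is modelled on the one for projective modules attached to a Kazhdan-Lusztig cell \cite{MS}.

\medskip

Section~\ref{sec:setup} fixes notation and collects the facts about root systems and blocks that we need. Section~\ref{sec:class} states the description of the maximal ideal as Theorem~\ref{thm:ideal}, deduces the module classification and discusses examples. Section~\ref{sec:tools} develops translation functors and residues. Section~\ref{sec:proof} proves Theorem~\ref{thm:ideal}, in two cases according to the sign of the norm of the Weyl vector.

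\section{The affine vertex operator superalgebras}\label{sec:setup}

From now on $\kappa\neq0$ and $\s\ne0$. We rescale the form so that $\kappa$ is a positive rational number.

\subsection{The finite dimensional Lie superalgebras}

Let $\Delta_{\bar0}$ and $\Delta_{\bar1}$ be the sets of even and odd roots, $Q$ the root lattice, $\rho$ the Weyl vector and
\[
c=(\rho,\rho),\qquad c_+=\max\{c,0\}.
\]
For $\mathfrak{psl}(n|n)$ we use the roots of $\mathfrak{gl}(n|n)$. The corresponding lattice grades $\V^k(\g)$ through an outer derivation. All ideals and subquotients are understood to be $Q$-graded, as the maximal ideal is.

Let $\fa$ be the real span of the roots or, in type $A$, the real span of the standard vectors $\varepsilon_i$ and $\delta_j$. It is the orthogonal sum $\fa_+\oplus\fa_-$ of a positive definite and a negative definite space. Here $\fa_+$ is spanned by the roots of $\s$ or, in type $A$ with $\s=\sll_m$, by $\varepsilon_1,\dots,\varepsilon_m$. A non-isotropic root lies in $\fa_+$ if it is a root of $\s$, and in $\fa_-$ otherwise.

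One case needs an adjustment. If $\g=D(2,1;a)$ with $a\notin\QQ$, then $\s=\sll_2$. We then compose the form on $Q$ with a $\QQ$-linear projection $\CC\to\QQ$ that makes the other two even root lengths negative. This changes no pairing with a root of $\s$. The only other property of the form that we shall use is the relation \eqref{eq:casimir} below, which survives the projection.

For an isotropic set $S$, let
\[
\fa_S=(\fa_+\cap S^\perp)\oplus(\fa_-\cap S^\perp)\cong S^\perp/\RR S .
\]
Let $\Phi_S^\pm$ be the root system of indivisible roots in $\fa_\pm\cap S^\perp$, with Weyl vector $\rho_S^\pm$. Finally, for $h\in\fa_+$, put
\[
\psi(h)=\frac14\sum_{\alpha\in\Delta_{\bar0}}|(\alpha,h)|-\frac14\sum_{\beta\in\Delta_{\bar1}}|(\beta,h)|.
\]

\begin{lem}\label{lem:roots}
Let $S$ be an isotropic set.
\begin{enumerate}
\item Every isotropic root orthogonal to $S$, other than those in $\pm S$, lies in $\fa_S$.
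\item The coset $\rho+Q$ pairs integrally with the coroots of $\Phi_S^\pm$.
\item We have $|\core|^2=c_+$. If $c<0$, then $(\rho_S^-,\rho_S^-)\le c$. If $c>0$, then $\s$ is simple and $|\rho_S^+|^2\ge c$. In that case equality holds only for maximal $S$, and then $\fa_-\cap S^\perp=0$.
\item $\psi(h)\le(\core,h)$ for all dominant $h\in\fa_+$.
\end{enumerate}
\end{lem}
\begin{proof}
Parts (1) and (2) are read off from the root systems. The roots orthogonal to $S$, other than $\pm S$, are those of $\mathfrak{gl}(m-|S|\,|\,n-|S|)$ or $\osp(m-2|S|\,|\,2n-2|S|)$ in the classical cases. For $S\neq\emptyset$ in $F(4)$, $G(3)$ and $D(2,1;a)$, they are those of $\sll_3$, $\sll_2$ and $0$. The Weyl vector of this smaller algebra again has norm $c$ \cite{DS,GSds}. For maximal $S$ its roots lie either all in $\fa_+$ or all in $\fa_-$. Since $\Phi_S^\pm$ shrinks as $S$ grows, part (3) follows by inspection of this list.

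For part (4), let $h_i$ be the pairing of $h$ with the $i$-th standard vector in $\fa_+$ and write $t_+=\max\{t,0\}$. For dominant $h$ one finds the following.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{llll}
\g&\so&\psi(h)&\core\\\hline
\sll(m|n),\ \mathfrak{psl}(n|n)&\sll_m&\sum_i(\frac{m+1}2-i)h_i-\frac n2\sum_i|h_i|&\pm\bigl(|\frac{m+1}2-i|-\frac n2\bigr)_+\\
\osp(m|2n)&\mathfrak{so}_m&\sum_i(\frac m2-n-i)|h_i|&(\frac m2-n-i)_+\\
\osp(m|2n)&\mathfrak{sp}_{2n}&\sum_i(n+1-\frac m2-i)h_i&(n+1-\frac m2-i)_+\\
F(4)&\mathfrak{so}_7&\frac12\min\{h_1+3h_2+h_3,\ 3h_1+h_2-h_3\}&\varepsilon_1+\varepsilon_2\\
G(3)&G_2&\frac12(\theta-\alpha,h)&\frac12\theta
\end{array}
\]
The first three rows give the $i$-th coordinate of $\core$, the sign in the first being that of $\frac{m+1}2-i$. In the last row, $\theta$ is the highest root and $\alpha$ is the short simple root. The inequality is evident in each row; for $F(4)$, bound the minimum by the mean. In the remaining cases $\core=0$ and $\so$ consists of one or two copies of $\sll_2$. For one copy, with root $\alpha$, the function $\psi$ is a negative multiple of $|(\alpha,h)|$. For two copies it is $-\frac12\bigl||(\alpha_1,h)|-|(\alpha_2,h)|\bigr|$.
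\end{proof}

We shall repeatedly use the following standard fact. A regular integral weight of a positive definite root system is at least as long as the Weyl vector, with equality only if it is conjugate to it.

\subsection{Affinisation and blocks}\label{sec:blocks}

We abbreviate $\V=\V^k(\g)$ and $\LL=\LL_k(\g)$, and write $\N$ for the maximal ideal. As $k$ is non-critical, the ideals of $\V$ are its $\widehat\g$ submodules.

We regard subquotients of $\V$ as $\widehat\s$ modules. All $\widehat\s$ modules in the proofs are graded by degree, bounded below and have finite dimensional homogeneous spaces. Let $D_\s$ be the Weyl-Kac denominator of $\widehat\s$, including the exponential of the affine Weyl vector. The \emph{numerator} of a module $\M$ is $D_\s\ch\M$. Its exponents have the form
\[
\hx=r\Lambda_0+\xi-n\delta,\qquad \xi\in\fa_+,
\]
and we also write $e^{\hx}=e^\xi q^n$. Here $r$ is the \emph{shifted level}, the level plus the dual Coxeter number of $\s$. At level $k$ it satisfies $r\ge\kappa>0$. If $\s$ has two simple factors, which requires $c\le0$, each has its own shifted level and formulae are to be read factorwise. We call $x=\xi/r$ the \emph{point} of $\hx$.

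Let $W$ be the Weyl group of $\s$ and $\hW\supset W$ the integral Weyl group of the vacuum module of $\widehat\s$ at level $k$. The latter acts on points as a discrete affine reflection group, and so divides $\fa_+$ into facets and alcoves. The stabiliser of $0$ is $W$. The group $\hW$ does not change if the level changes by an \emph{integral level} $\ell$, meaning one for which $\ell\Lambda_0$ is an integral weight. We write $\bar w$ for the linear part of $w\in\hW$. A point, or a weight with this point, is \emph{regular} if no reflection in $W$ fixes it.

We use the following standard facts \cite{KK,DGK}; for $\s=\osp(1|2n)$ see \cite[Sec.~1]{GSsnow}.
\begin{itemize}
\item Each module is a direct sum $\M=\bigoplus_\sigma\M_\sigma$ of \emph{blocks}, indexed by $\hW$-orbits $\sigma$, and the numerator of $\M_\sigma$ is supported on $\sigma$.
\item For $\hx$ regular, dominant and integral for $\s$, there is a \emph{Weyl module} $\Weyl(\hx)$, induced from a simple finite dimensional $\s$ module. Its numerator is $\sum_{w\in W}\det(w)e^{w\hx}$. We denote its simple quotient by $\Irr(\hx)$.
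\item The contragredient dual is exact, preserves blocks, commutes with tensor products and fixes simple modules. Hence a self-dual quotient of $\Weyl(\hx)^{\oplus d}$ is a sum of copies of $\Irr(\hx)$.
\end{itemize}
In type $A$, the component of $\xi$ orthogonal to the roots of $\s$ is merely an extra label, fixed by $\hW$.

By the Poincar\'e-Birkhoff-Witt theorem, $\V$ is filtered by Weyl modules, its \emph{Weyl factors}. They are induced from the simple $\s$ summands of $\Sym\bigl((\g/\s)\otimes t^{-1}\CC[t^{-1}]\bigr)$. The first factor is the subalgebra $\V^k(\s)$. Note that the weights of $\g/\s$ with a non-zero component in $\fa_+$ are exactly the isotropic roots.

\section{Annihilators and module classification}\label{sec:class}

The following consequence of locality is well known; compare \cite[Prop.~11.9]{DL}.

\begin{lem}\label{lem:local}
Let $\M$ be a module, possibly twisted, over a vertex superalgebra $\mathsf B$, and let $\I$ be a subset of $\mathsf B$. Let $\I\M$ be the span of the images of all modes of elements of $\I$, and let $\M^\I$ be their common kernel. Both are submodules. In particular, if $\M$ is simple and $\U\subset\mathsf B$ is a subalgebra, then every non-zero $\U$ submodule of $\M$ has the same annihilator in $\U$ as $\M$.
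\end{lem}
\begin{proof}
Let $a\in\I$, $b\in\mathsf B$ and $v\in\M$. By locality, $(z-w)^N b(w)a(z)v$ has coefficients in $\I\M$ for large $N$. The series $b(w)a(z)v$ is an iterated Laurent series, and multiplication by $z-w$ is injective on such series with coefficients in $\M/\I\M$. Hence $b(w)a(z)v$ has coefficients in $\I\M$. Similarly, if $v\in\M^\I$, then $(z-w)^Na(z)b(w)v=0$ and so $a(z)b(w)v=0$.
\end{proof}

\begin{thm}\label{thm:ideal}
Let $\I=\N\cap\V^k(\so)$.
\begin{enumerate}
\item $\I$ is the annihilator $\I_k$ of $\Irr_\nu$.
\item $\N$ is generated by $\I$.
\item If $(\beta,\core)<\kappa$ for all isotropic roots $\beta$, then every ideal of $\V$ is generated by its intersection with $\V^k(\s)$.
\end{enumerate}
\end{thm}

The proof occupies Sections~\ref{sec:tools} and \ref{sec:proof}. We first draw the consequences.

\begin{thm}\label{thm:class}
Let $\M$ be a smooth level $k$ module over $\widehat\g$, in the Neveu-Schwarz or the Ramond sector. Then $\M$ is an $\LL_k(\g)$ module if and only if $\I_k$ annihilates it. If $\M$ is simple, it suffices that $\I_k$ annihilates one non-zero vector.
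\end{thm}
\begin{proof}
The annihilator of $\M$ in $\V$ is an ideal. By Theorem~\ref{thm:ideal}, it contains $\N$ if and only if it contains $\I_k$. The last claim follows from Lemma~\ref{lem:local}.
\end{proof}

No finiteness assumption is made, so the theorem applies equally to highest weight, relaxed highest weight and Whittaker modules and to their spectral flows.

\begin{rmk}
We point out some special cases.
\begin{enumerate}
\item Suppose that $\s=\so$ and that $(\beta,\core)<\kappa$ for all isotropic $\beta$. Then $\nu=0$, so $\I_k$ is the maximal ideal of $\V^k(\s)$. The $\LL_k(\g)$ modules are then exactly the smooth modules that restrict to $\LL_k(\s)$ modules. This covers every level with $c\le0$ and $\s=\so$, and hence all non-critical levels of $\mathfrak{psl}(n|n)$ and $D(2,1;a)$ with $\s\neq0$. In the standard normalisation, it also covers the non-admissible level $k=-1$ of $F(4)$, of $G(3)$ and of $\sll(m|n)$ with $m\ge n+2$.
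\item Suppose that $\s=\so$ and that $\core/\kappa$ lies in the closed fundamental alcove of $\hW$, off the walls that miss the origin. For $\sll(m|n)$ with $\kappa=p/u$ in lowest terms, this is the admissibility condition $p\ge m-n$. By \eqref{eq:star} below, the point of $\Irr_\nu$ then lies in the open fundamental alcove, so $\Irr_\nu$ is admissible. By \cite{Ara}, the ideal $\I_k$ is again maximal.
\item For $\sll(m|n)$ with $\s=\sll_m$, put $t_i=(\varepsilon_i,\core)/\kappa$. One choice of $y$ gives
\[
\nu|_\s=n\sum_{t_i>0}(\lceil t_i\rceil-1)\,\varepsilon_i+n\sum_{t_i<0}\lceil t_i\rceil\,\varepsilon_i .
\]
For $\sll(4|1)$ at $k=-2$, this is the highest weight of the dual vector representation.
\item For the $\osp(1|2)$ minimal models of \cite{Wood}, $\N$ is non-zero, and hence so is $\I_k$. Since $\V^k(\sll_2)$ has at most one non-zero proper ideal, their modules are the smooth modules that restrict to $\LL_k(\sll_2)$ modules.
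\end{enumerate}
\end{rmk}

\section{Translation and residues}\label{sec:tools}

This section contains the two tools needed for Theorem~\ref{thm:ideal}. They are independent of each other.

\subsection{Translation functors and annihilators}

In this subsection $\s$ is simple and points are taken in the span of its roots. We write $\U_r$ for the universal affine vertex operator superalgebra of $\s$ at shifted level $r$, and $\rho_\s$ for the Weyl vector of $\s$. All shifted levels are positive and differ by integral levels. We call $r$ \emph{large} if it exceeds a sufficiently large constant; in particular, $\rho_\s/r$ then lies in the open fundamental alcove.

Every integral weight $\hat\tau$ of positive level $\ell$ is an extremal weight of a simple integrable module $\E$. It occurs in $\E$ with multiplicity one, $\ch\E$ is $\hW$-invariant, and every weight of $\E$ has norm at most $(\hat\tau,\hat\tau)$ \cite{Kac,Kac78}. Integrable highest weight modules of level $\ell$, and tensor products of such modules of total level $\ell$, are modules over the simple quotient $\LL_\ell=\LL_\ell(\s)$ \cite{FZ,KWang}.

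If $\hx$ and $\hx'$ have shifted levels $r,r'$ and points $x,x'$, then a direct computation gives
\begin{equation}\label{eq:dist}
(w\hx-\hx',w\hx-\hx')=rr'\,|wx-x'|^2+\text{const},\qquad w\in\hW,
\end{equation}
with a constant independent of $w$.

\begin{lem}\label{lem:jantzen}
Suppose that $x$ and $x'$ lie in the same facet and put $\hat\tau=\hx'-\hx$. Let $F$ be a $\hW$-invariant series in which $e^{\hat\tau}$ has coefficient $1$ and all exponents have norm at most $(\hat\tau,\hat\tau)$. If $Y$ is supported on $\hW\hx$, then the coefficient of $e^{w\hx'}$ in $YF$ is that of $e^{w\hx}$ in $Y$.
\end{lem}
\begin{proof}
By invariance we may take $w=1$. If $w'\hx\ne\hx$, then $|w'x-x'|>|x-x'|$, since $x$ and $x'$ lie in the same facet. By \eqref{eq:dist}, $\hx'-w'\hx$ is then not an exponent of $F$.
\end{proof}

If $\hat\tau$ is integral of positive level, take $F=\ch\E$ and define the \emph{translation functor} $T\M=(\M\otimes\E)_{\hW\hx'}$ on the block $\hW\hx$. It is exact and commutes with duality. By the lemma, it sends non-zero modules to non-zero modules. Since $\Weyl(\hx)\otimes\E$ is filtered by Weyl modules, the lemma also gives $T\Weyl(\hx)=\Weyl(\hx')$. Self-duality then gives $T\Irr(\hx)=\Irr(\hx')$.

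The diagonal action embeds $\U_{r+\ell}$ into $\U_r\otimes\LL_\ell$. For an ideal $\J\subset\U_r$, put
\[
\J^{(\ell)}=(\J\otimes\LL_\ell)\cap\U_{r+\ell}.
\]
If $\E$ is a simple $\LL_\ell$ module, the $\U_r\otimes\LL_\ell$ submodules of $\M\otimes\E$ are the $\M'\otimes\E$ with $\M'\subset\M$. In particular, all ideals of $\U_r\otimes\LL_\ell$ have the form $\J\otimes\LL_\ell$. It follows that
\begin{equation}\label{eq:ann}
\Ann(\M\otimes\E)=(\Ann\M)^{(\ell)}
\end{equation}
for every non-zero $\LL_\ell$ module $\E$.

\begin{lem}\label{lem:large}
Let $r$ be large.
\begin{enumerate}
\item If $\J\subsetneq\J'$ are ideals of $\U_r$, then $\J^{(\ell)}\subsetneq\J'^{(\ell)}$.
\item Every ideal of $\U_r$ is generated by its intersection with the affine vertex subalgebra of $\so$.
\end{enumerate}
\end{lem}
\begin{proof}
The points $\rho_\s/r$ and $\rho_\s/(r+\ell)$ lie in the same alcove. Tensoring with $\LL_\ell$ therefore defines a translation functor $T$ with $T\U_r=\U_{r+\ell}$, and hence with $T\J=\J^{(\ell)}$. Part (1) follows, because $T(\J'/\J)\ne0$.

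For part (2), we may assume that $\s=\osp(1|2n)$. The quotient of the denominators of $\widehat\s_{\bar0}$ and $\widehat\s$ is
\[
F=\prod_{j=1}^n(e^{\delta_j/2}+e^{-\delta_j/2})\prod_{i\ge1}(1+q^ie^{\delta_j})(1+q^ie^{-\delta_j}).
\]
By the Jacobi triple product identity, $F$ satisfies the hypotheses of Lemma~\ref{lem:jantzen}, with $\hat\tau$ the difference of the two affine Weyl vectors. The points of the two vacuum weights lie in the same alcove. So the vacuum block of $\U_r$ as an $\widehat\s_{\bar0}$ module has a single Weyl factor, and is thus the affine vertex subalgebra of $\so$. The lemma also shows that every non-zero subquotient of $\U_r$ has a non-zero component in this block. Apply this to the quotient of an ideal by the ideal which its intersection generates.
\end{proof}

The next result says that, for a Weyl module which is minimal in its block, the simple quotient is cut out by its own annihilator.

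\begin{prop}\label{prop:weyl}
Let $\Weyl(\hx)$ be a Weyl module with point $x$. Suppose that there is a rational point $h$ in the closure of the facet of $x$ such that
\begin{equation}\label{eq:minimal}
|wh|>|h|\quad\text{whenever $w\in\hW$ and $wx$ is regular but not in $Wx$.}
\end{equation}
Let $\I_0$ be the annihilator of $\Irr(\hx)$ in the affine vertex algebra of $\so$. Then $\Weyl(\hx)/\I_0\Weyl(\hx)=\Irr(\hx)$.
\end{prop}
\begin{proof}
The idea is to translate to a large level, where the quotient becomes a direct summand of a self-dual module.

Let $r$ be the shifted level of $\hx$. Choose $\gamma>0$ such that $|wh|>|h|$ implies $|wh|\ge|h|+4\gamma$. Choose a positive integral level $a$ such that $r_1=r+a$ is large and $x_1=\rho_\s/r_1$ has length less than $\gamma$. Then choose a positive integral level $b$ such that, with $\ell=a+b$, the weight
\[
\hx_2=\hx+\ell(\Lambda_0+h)
\]
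differs from $\hx$ by an integral weight, and its point $x_2$ satisfies $|x_2-h|<\gamma$. The point $x_2$ lies between $x$ and $h$, hence in the facet of $x$. Let $T$ be the translation functor from $\hx$ to $\hx_2$, defined by a module $\E$. Write $\Weyl_2=\Weyl(\hx_2)$ and $\Irr_2=\Irr(\hx_2)$.

Let $\J\subset\U_r$ be the annihilator of $\Irr(\hx)$, and put $\J_1=\J^{(a)}$ and $\J_2=\J^{(\ell)}$. Applying \eqref{eq:ann} to $\Irr(\hx)\otimes\LL_a\otimes\LL_b$ gives $\J_2=\J_1^{(b)}$. Since $\Irr_2$ is contained in the simple $\U_r\otimes\LL_\ell$ module $\Irr(\hx)\otimes\E$, Lemma~\ref{lem:local} gives $\Ann\Irr_2=\J_2$.

Let $\M=\Weyl(\hx)/\I_0\Weyl(\hx)$. The intersection of $\J_2$ with the affine vertex subalgebra of $\so$ lies in $\I_0\otimes\LL_\ell$, so it annihilates $\M\otimes\E$. By Lemma~\ref{lem:large}(2), $\J_2$ does too. Thus $T\M$ is a quotient of $\overline\Weyl_2=\Weyl_2/\J_2\Weyl_2$. As $T$ is exact and kills no non-zero module, it suffices to show that $\overline\Weyl_2$ is simple.

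Let $\hx_1$ be the shifted highest weight of $\U_{r_1}$, whose point is $x_1$. Let $\E'$ be the simple integrable module of level $b$ with extremal weight $\hx_2-\hx_1$, and define the exact functor
\[
P\M'=(\M'\otimes\E')_{\hW\hx_2}.
\]
We claim that $P\U_{r_1}=\Weyl_2$. The Weyl factors of $\U_{r_1}\otimes\E'$ have shifted highest weights $\hx_1+\hat\tau$, where $\hat\tau$ runs over the weights of the $\s$-highest weight vectors of $\E'$. If $w\hx_2$ is one of them, then $|wx_2-x_1|\le|x_2-x_1|$ by \eqref{eq:dist}. But if $wx_2\neq x_2$ is regular and dominant, then \eqref{eq:minimal} gives
\[
|wx_2-x_1|>|wh|-2\gamma\ge|h|+2\gamma>|x_2-x_1|.
\]
So only $\hx_2$ can occur. It occurs exactly once, since $\hx_2-\hx_1$ is extremal and dominant for $\s$. This proves the claim.

By Lemma~\ref{lem:local}, $\J_2(\U_{r_1}\otimes\E')$ is a $\U_{r_1}\otimes\LL_b$ submodule. It therefore equals $\J'\otimes\E'$ for an ideal $\J'\subset\J_1$. As $\J_2$ annihilates $(\U_{r_1}/\J')\otimes\E'$, we have $\J_1^{(b)}\subset\J'^{(b)}$. Hence $\J'=\J_1$, by Lemma~\ref{lem:large}(1). Taking blocks, we obtain
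\[
\overline\Weyl_2=P(\U_{r_1}/\J_1).
\]

Let $v\in\U_{r_1}\otimes\E'$ be the highest weight vector of $\Weyl_2$. It does not lie in $\J_1\otimes\E'$, because $\overline\Weyl_2$ maps onto $\Irr_2$. Let $\mathsf K$ be the smallest ideal containing $\J_1$ with $v\in\mathsf K\otimes\E'$. It is finitely generated over $\J_1$, so it has a maximal proper submodule $\mathsf K'\supset\J_1$. Then $P(\U_{r_1}/\mathsf K')$ is a non-zero quotient of $\Weyl_2$, so $\mathsf K'^{(b)}$ annihilates $\Irr_2$. This means $\mathsf K'^{(b)}\subset\J_1^{(b)}$, whence $\mathsf K'=\J_1$.

Thus $\mathsf K/\J_1$ is simple, and so self-dual. The module $P(\mathsf K/\J_1)$ contains the generator of $\overline\Weyl_2$ and hence equals $\overline\Weyl_2$. So $\overline\Weyl_2$ is a self-dual quotient of a Weyl module, and is therefore simple.
\end{proof}

\subsection{Residues along isotropic roots}

We now view $e^\mu$ as the function $z\mapsto e^{(\mu,z)}$ on $\fa\otimes\CC$. The Laplacian $\nabla^2$ acts on it by the scalar $(\mu,\mu)$. An \emph{exponential sum} is a finite linear combination of such functions whose exponents lie in a single coset of a lattice. Up to an exponential factor it is a Laurent polynomial, so a quotient of exponential sums without poles is an exponential sum. For $v\in\fa$, let $\deg_vX$ be the maximum of $(\mu,v)$ over the exponents $\mu$ of $X$. We extend $\deg_v$ additively to quotients.

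Let $B$ be a set of isotropic roots, no two of them opposite. Let $X$ be an exponential sum with exponents in a coset of $Q$, and suppose that
\begin{equation}\label{eq:G}
G=\frac{X}{\prod_{\beta\in B}(1+e^\beta)}\quad\text{satisfies}\quad\nabla^2G=c'G.
\end{equation}
A \emph{wall} for an isotropic set $S\subset B$ is a translate $H$ of $S^\perp\otimes\CC$ on which $1+e^\beta$ vanishes for every $\beta\in S$. The \emph{residue} of $G$ along $H$ is
\[
\Res_HG=\frac{X}{\prod_{\beta\in B\setminus S}(1+e^\beta)}\bigg|_H .
\]
It is well defined by Lemma~\ref{lem:roots}(1). Exponents of functions on $H$ are classes modulo $\RR S$.

\begin{lem}\label{lem:residue}
The function $\Res_HG$ is invariant under translation by $\CC S$. As a function on $\fa_S\otimes\CC$, it is an eigenfunction of the Laplacian with eigenvalue $c'$. It is an exponential sum divided by the product of the $1+e^\beta$ over those $\beta\in B\setminus S$ which are orthogonal to $S$.
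\end{lem}
\begin{proof}
By Lemma~\ref{lem:roots}(1), the residue can be taken one root at a time, so we may assume that $S=\{\beta\}$. Pick an isotropic vector $\beta^*$ orthogonal to $\fa_S$ with $(\beta,\beta^*)=1$. Write
\[
z=z_0+t\beta^*+t'\beta+z',\qquad z_0\in H,\quad z'\in\fa_S\otimes\CC .
\]
Then $\nabla^2=2\partial_t\partial_{t'}+\nabla_{z'}^2$ and $G=-t^{-1}\Res_HG+O(1)$. The coefficients of $t^{-2}$ and $t^{-1}$ in \eqref{eq:G} give the first two claims. A function invariant under translation by $\CC\beta$ has no poles on hyperplanes that are not parallel to $\beta$. So the factors $1+e^{\beta'}$ with $(\beta',\beta)\ne0$ cancel, which is the third claim.
\end{proof}

\begin{lem}\label{lem:bounded}
Suppose that $G\ne0$ and that $\deg_vG\le0$ for all $v\in\fa_+$. Then there are an isotropic set $S\subset B$, possibly empty, and a wall $H$ for $S$, such that $\Res_HG$ is a non-zero exponential sum. Its exponents lie in $\fa_-\cap S^\perp$ and have norm $c'$.
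\end{lem}
\begin{proof}
Choose $S$ maximal such that some wall has non-zero residue. By Lemma~\ref{lem:residue} and maximality, this residue has no poles. It is therefore an exponential sum with exponents in $\fa_S$ of norm $c'$.

Let $v\in\fa_+\cap S^\perp$. Restriction to $H$ does not increase $\deg_vX$. It does not change $\deg_v(1+e^\beta)$ for $\beta\in B\setminus S$, and this degree is $0$ for $\beta\in S$. Hence $\deg_v\Res_HG\le0$. As this holds for both $v$ and $-v$, the exponents are orthogonal to $\fa_+\cap S^\perp$.
\end{proof}

\section{The proof of Theorem \ref{thm:ideal}}\label{sec:proof}

Throughout this section, $h_0=\core/\kappa$ and $r$ is the shifted level of $\widehat\s$ at level $k$.

\subsection{A maximum principle}

The Weyl-Kac denominator of $\widehat\g$ factorises as $D=D_\s D_-/\Theta$. Here
\[
\Theta=\prod_{\beta}(e^{\beta/2}+e^{-\beta/2})\prod_{i\ge1}(1+q^ie^\beta)(1+q^ie^{-\beta}),
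\]
with $\beta$ running over the positive isotropic roots. The remaining factor $D_-$ is a power series in $q$ whose exponents lie in $\fa_-$. For a subquotient $\M$ of $\V$, put
\[
X_\M=D_-D_\s\ch\M .
\]
This series is skew under the finite Weyl group of $\g_{\bar0}$. Expand $\ch\M$ in Verma characters and use that the Sugawara operator $L_0$ measures the degree. One finds that every term $e^\mu q^n$ of $D\ch\M$ satisfies
\begin{equation}\label{eq:casimir}
(\mu,\mu)=c+2\kappa n,\qquad\text{that is,}\qquad(\nabla^2-2\kappa q\partial_q-c)\,\frac{X_\M}{\Theta}=0 .
\end{equation}

For $h\in\fa_+$, put $\deg_h(e^\mu q^n)=(\mu,h)-n$. Suppose that a series $Y$ has only finitely many terms of degree above any given bound. We then write $\deg_hY$ for the maximal degree and $Y_h$ for the sum of the terms attaining it, the \emph{leading form}. Leading forms are multiplicative. Define
\[
\Omega(h)=\deg_h\Theta+\tfrac\kappa2|h|^2,\qquad m(\hx,h)=\deg_he^{\hx}-\Omega(h),\qquad u_\M(h)=\deg_hX_\M-\Omega(h).
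\]
Thus $u_\M(h)$ is the maximum of $m(\hx,h)$ over the exponents $\hx$ of the numerator of $\M$. The function $\Omega$ is strictly convex and grows at least quadratically.

Comparing the Killing forms of $\g$ and $\s$ gives $\sum_\beta(\beta,\eta)\beta=(r-\kappa)\eta$ for $\eta$ in the span of the roots of $\s$. By the triple product identity, $\Theta$ is therefore invariant under $\hW$, acting at level $r-\kappa$. For a weight $\hx$ of any level $\ell$, the quantity
\[
\deg_he^{\hx}-\tfrac\ell2|h|^2=(\hx,\Lambda_0+h-\tfrac12|h|^2\delta)
\]
is unchanged when $w\in\hW$ is applied to both $\hx$ and $h$. It follows that $\Omega(h)-\frac r2|h|^2$ is $\hW$-invariant and that
\begin{equation}\label{eq:inv}
m(w\hx,wh)=m(\hx,h),\qquad w\in\hW.
\end{equation}

For the vacuum module itself, we have
\begin{equation}\label{eq:XV}
X_\V=\prod_\alpha(e^{\alpha/2}-e^{-\alpha/2})\prod_{\beta\ \mathrm{isotropic}}\ \prod_{i\ge1}(1+q^ie^\beta),
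\end{equation}
where $\alpha$ runs over the positive indivisible non-isotropic roots. Hence $u_\V(h)=\psi(h)-\frac\kappa2|h|^2$. By Lemma~\ref{lem:roots}, this is at most $\frac{c_+}{2\kappa}-\frac\kappa2|h-h_0|^2$ for dominant $h$. Together with the description of the Weyl factors in Section~\ref{sec:blocks}, this shows that the shifted highest weight $\hx$ of any Weyl factor of $\V$ satisfies
\begin{equation}\label{eq:bound}
m(\hx,h)\le u_\V(h)\le\frac{c_+}{2\kappa},\qquad\text{and}\qquad u_\V(h)=\frac{c_+}{2\kappa}\ \text{ only if }h\in Wh_0 .
\end{equation}

Since $u_\V(h)\to-\infty$ as $|h|\to\infty$, only finitely many Weyl factors have $\max_hm(\hx,h)$ above a given bound. Every exponent of the numerator of a subquotient $\M$ is $\hW$-conjugate to the shifted highest weight of a Weyl factor, and $\max_hm(\hx,h)$ is constant on $\hW$-orbits. Each orbit has only finitely many elements with $\deg_h$ above a given bound. It follows that $X_\M$ has leading forms, and that for $\M\neq0$ the function $u_\M$ attains a maximum, which is at most $c_+/2\kappa$.

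We put
\[
G_{\M,h}=e^{-\kappa h}\,\frac{(X_\M)_h}{\Theta_h}\bigg|_{q=1}.
\]
Setting $q=1$ loses nothing, because the power of $q$ in a term of a leading form is determined by its exponent. Up to a monomial, $\Theta_h$ is a product of one factor $1+e^\beta$ for each pair $\pm\beta$ of isotropic roots with $(\beta,h)\in\ZZ$. So $G_{\M,h}$ is a quotient as in \eqref{eq:G}, and the exponents of its numerator lie in $\rho-\kappa h+Q$.

\begin{prop}\label{prop:max}
Let $\M$ be a non-zero subquotient of $\V$. Then the maximum of $u_\M$ is exactly $c_+/2\kappa$. If $c>0$ and $h$ is a point where the maximum is attained, then there are an isotropic set $S$ and a wall $H$ for $S$ such that $\Res_HG_{\M,h}$ is a non-zero constant.
\end{prop}
\begin{proof}
Let $h$ be a maximum point and $G=G_{\M,h}$. Multiplying \eqref{eq:casimir} by $\Theta^3$ gives an identity in which every term is a product of derivatives of $X_\M$, $\Theta$ and $\Theta$. These derivatives preserve $\deg_h$, so the identity also holds for the leading forms. On a term $e^\mu q^n$ of degree $d$, the operator $q\partial_q$ acts as $(\mu,h)-d$. Completing the square gives
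\[
\nabla^2G=c'G,\qquad c'=c-2\kappa u_\M(h).
\]

The one-sided derivative of $u_\M$ at $h$ in a direction $v\in\fa_+$ is $\deg_vG$. It is at most $0$, since $h$ is a maximum point. Lemma~\ref{lem:bounded} therefore provides a non-zero residue whose exponents lie in $\fa_-\cap S^\perp$ and have norm $c'$. In particular, $c'\le0$.

The residue is skew under the reflections of $\Phi_S^-$, so its exponents are regular for $\Phi_S^-$. They are also integral for $\Phi_S^-$, by Lemma~\ref{lem:roots}(2). If $c<0$, Lemma~\ref{lem:roots}(3) thus gives $c'\le c$. In all cases $c'\le\min\{c,0\}$, which says that $u_\M(h)\ge c_+/2\kappa$. The opposite inequality was noted above. If $c>0$, then $c'=0$ and all exponents of the residue vanish.
\end{proof}

For $c>0$, we call a pair $(h,S)$ as in the proposition a \emph{contact} of $\M$.

We record one more consequence of the bound. Let $\s$ be simple, and let $\hz$ be an exponent of the numerator of $\M$ with $m(\hz,h)=c_+/2\kappa$. The function $m(\hz,-)$ is strictly concave, so $h$ is its unique maximum point. Since $\Omega(h)-\frac r2|h|^2$ is $\hW$-invariant, the point of $\hz$ is strictly closer to $h$ than to any other point of $\hW h$. Hence
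\begin{equation}\label{eq:star}
h\text{ lies in the closure of the facet of the point of }\hz .
\end{equation}

\subsection{The case when $c\le0$}

We begin with part (3) of Theorem~\ref{thm:ideal}, for arbitrary $c$. Assume that $(\beta,h_0)<1$ for all isotropic $\beta$, and let $\sigma_0$ be the block of the vacuum vector.

For $h\in Wh_0$, every generator of $\Sym\bigl((\g/\s)\otimes t^{-1}\CC[t^{-1}]\bigr)$ has negative degree $\deg_h$. By \eqref{eq:bound}, the only Weyl factor of $\V$ for which $m(\hx,-)$ can reach $c_+/2\kappa$ is then $\V^k(\s)$. By Proposition~\ref{prop:max} it does reach this value. Using \eqref{eq:inv} and the proposition again, we conclude that
\begin{equation}\label{eq:vacblock}
\V_{\sigma_0}=\V^k(\s),\qquad\M_{\sigma_0}\ne0\ \text{ for every non-zero subquotient $\M$ of $\V$.}
\end{equation}
Applied to the quotient of an ideal $\J$ by the ideal generated by $\J\cap\V^k(\s)=\J_{\sigma_0}$, this proves part (3).

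Now let $c\le0$. Then $h_0=0$ and $\nu=0$, so \eqref{eq:vacblock} holds. The module $\LL_{\sigma_0}$ is a self-dual quotient of $\V^k(\s)$ and is therefore $\Irr_0$. The ideal $\I$ is the annihilator of $\LL$ in $\V^k(\so)$, so part (1) follows from Lemma~\ref{lem:local}.

If $\s=\so$, part (2) is a special case of part (3). Otherwise $\s$ is simple. By \eqref{eq:star}, Proposition~\ref{prop:weyl} applies to the vacuum module with $h=0$; condition \eqref{eq:minimal} holds because the stabiliser of $0$ is $W$. Hence $(\V/\I\V)_{\sigma_0}=\Irr_0$ and $(\N/\I\V)_{\sigma_0}=0$. By \eqref{eq:vacblock}, $\N=\I\V$.

\subsection{The case when $c>0$}

Here $\s$ is simple. The block that detects a subquotient will be singular, and need not be the vacuum block. For a point $h$ and an isotropic set $S$, let $\hW_{h,S}$ be the group generated by those reflections in $\hW$ which fix $h$ and whose roots are orthogonal to $S$. Stabilisers in an affine reflection group are generated by reflections. So $\hW_{h,S}$ consists of all elements of $\hW$ that fix $h$ and whose linear part fixes $S$ pointwise.

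\begin{lem}\label{lem:fixed}
Let $(h,S)$ be a contact of $\M$. Then $\kappa h\in\rho+Q+\RR S$. Moreover, the numerator of $\M$ has an exponent $\hz$ which is fixed by $\hW_{h,S}$ and satisfies $m(\hz,h)=c/2\kappa$.
\end{lem}
\begin{proof}
On the wall $H$ and at $q=1$, we have
\begin{equation}\label{eq:onwall}
(X_\M)_h=C\,e^{\kappa h}\,\frac{\Theta_h}{\prod_{\beta\in S}(1+e^\beta)},\qquad C\ne0 .
\end{equation}
Comparing exponents modulo $\RR S$ gives the first claim.

Choose $v\in\RR S+(\fa_-\cap S^\perp)$ generic. By Lemma~\ref{lem:roots}(1), no isotropic root outside $\pm S$ is orthogonal to $v$. So the part of $\Theta_h$ on which $\deg_v$ is maximal has the form $e^\tau\prod_{\beta\in S}(1+e^\beta)$. By \eqref{eq:onwall}, $(X_\M)_h$ has an exponent $\zeta\in\tau+\kappa h+\RR S$.

A reflection in $\hW_{h,S}$, with root $\alpha$, acts at level $r-\kappa$ and preserves $\Theta_h$, $v$ and $S$. It therefore fixes $\tau$, which means that $(\tau,\alpha)=(r-\kappa)(h,\alpha)$. Thus $(\zeta,\alpha)=r(h,\alpha)$, so the reflection, acting at level $r$, fixes $\zeta$. Finally, the leading form of $D_-$ only involves $\fa_-$. The numerator of $\M$ therefore has an exponent $\hz$ with the same degree and the same $\fa_+$ component as this term.
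\end{proof}

\begin{lem}\label{lem:unique}
Let $h$, $S$ and $\hz$ be as in Lemma~\ref{lem:fixed}. If $w\in\hW$ and $w\hz$ is regular, then $|wh|\ge|h_0|$. The regular weights $w\hz$ with $|wh|=|h_0|$ are all conjugate under $W$.
\end{lem}
\begin{proof}
The group $\hW$ preserves the coset of the root lattice containing the exponents of the numerator, and also the one containing the exponents of $\Theta$. So it preserves the coset of $\kappa\Lambda_0+\rho$. Consequently, $\kappa wh\in\rho+Q+\RR\bar wS$, and $\kappa wh$ is integral for $\Phi=\Phi^+_{\bar wS}$.

The weight $w\hz$ is fixed by $\hW_{wh,\bar wS}$. If $w\hz$ is regular, then this group contains no reflection of $W$, so no root of $\Phi$ is orthogonal to $wh$. Thus $\kappa wh$ is regular and integral for $\Phi$. Lemma~\ref{lem:roots}(3) gives $|\kappa wh|^2\ge c=|\kappa h_0|^2$. If equality holds, then $\kappa wh$ is conjugate to the Weyl vector of $\Phi$ under the Weyl group of $\Phi$.

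For the second claim, we may replace $(h,S,\hz)$ by a $\hW$-conjugate. So assume that $\hz$ and $w\hz$ are both regular, with $|h|=|wh|=|h_0|$. Then $\kappa\bar wh$ and $\kappa wh$ are both conjugate to the Weyl vector of $\bar w\Phi_S^+$. Hence there is an element $w'$ of the Weyl group of $\Phi_S^+$ with $wh=\bar ww'h$. The element $(\bar ww')^{-1}w$ fixes $h$, and its linear part $w'^{-1}$ fixes $S$ pointwise. It therefore lies in $\hW_{h,S}$ and fixes $\hz$. So $w\hz=\bar ww'\hz\in W\hz$.
\end{proof}

\begin{lem}\label{lem:notouch}
The maximal ideal satisfies $u_\N(h)<c/2\kappa$ for all $h\in Wh_0$.
\end{lem}
\begin{proof}
We may assume that $\N\neq0$ and, as $u_\N$ is $W$-invariant, that $h=h_0$. If the claim fails, then $\N$ has a contact $(h_0,S)$, with wall $H$. A reflection in a root of $\Phi_S^+$ orthogonal to $h_0$ would change the sign of the residue, which is a non-zero constant. So $\kappa h_0$ is regular for $\Phi_S^+$, and it is integral by Lemma~\ref{lem:fixed}. Since $|\kappa h_0|^2=c$, Lemma~\ref{lem:roots}(3) shows that $S$ is maximal, that $\fa_-\cap S^\perp=0$ and that $h_0$ lies in the span of $\Phi_S^+$. In particular, $h_0$ is orthogonal to $S$.

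Write $X_\N/\Theta=\sum_nG_nq^n$. By \eqref{eq:casimir}, each $G_n$ has the form \eqref{eq:G}, with $c'=c+2\kappa n$. As $S$ is maximal, Lemma~\ref{lem:residue} shows that $R_n=\Res_HG_n$ is an exponential sum whose exponents lie in $\fa_+$ and have norm $c+2\kappa n$. Hence $R=\sum_nR_nq^n$ has a leading form at $h_0$. On $H$ we have
\[
X_\N=R\cdot\frac{\Theta}{\prod_{\beta\in S}(1+e^\beta)} .
\]
Taking leading forms at $h_0$ and comparing with \eqref{eq:onwall} shows that $R$ contains a term $e^{\kappa h_0}q^n$. Since $|\kappa h_0|^2=c$, we must have $n=0$. But $R_0=0$, because $\N$ has no vectors of degree $0$. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:block}
Let $\hz$ be as in Lemma~\ref{lem:fixed} and let $\sigma=\hW\hz$. Then there are $\hx\in\sigma$ and $d\ge1$ such that
\[
\V_\sigma\cong\Weyl(\hx)^{\oplus d},\qquad(\V/\I\V)_\sigma=\LL_\sigma\cong\Irr(\hx)^{\oplus d}.
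\]
Moreover, $\I$ is the annihilator of $\Irr(\hx)$ in $\V^k(\so)$.
\end{lem}
\begin{proof}
The block $\V_\sigma$ is non-zero, because $\M_\sigma$ is. Let $\hx=w\hz$ be the shifted highest weight of one of its Weyl factors. By \eqref{eq:inv}, $m(\hx,wh)=c/2\kappa$, so $wh\in Wh_0$ by \eqref{eq:bound}. Since $\hx$ is regular and dominant, Lemma~\ref{lem:unique} shows that it is the same for all Weyl factors. There are finitely many of these, so $\V_\sigma\cong\Weyl(\hx)^{\oplus d}$.

If $\N_\sigma$ met the top space of $\V_\sigma$, then $\hx$ would be an exponent of the numerator of $\N$. This would give $u_\N(wh)=c/2\kappa$, contradicting Lemma~\ref{lem:notouch}. So $\LL_\sigma$ has the same top space as $\V_\sigma$. Being self-dual, it is isomorphic to $\Irr(\hx)^{\oplus d}$. Lemma~\ref{lem:local} now shows that $\I$ is the annihilator of $\Irr(\hx)$ in $\V^k(\so)$.

By \eqref{eq:star} and Lemma~\ref{lem:unique}, the weight $\hx$ and the rational point $wh$ satisfy the hypotheses of Proposition~\ref{prop:weyl}. Hence $(\V/\I\V)_\sigma=\V_\sigma/\I\V_\sigma\cong\Irr(\hx)^{\oplus d}$, and its surjection onto $\LL_\sigma$ is an isomorphism.
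\end{proof}

We can now prove part (2) of Theorem~\ref{thm:ideal}. By Lemma~\ref{lem:local}, the ideal generated by $\I$ is $\I\V$. Suppose that $\M=\N/\I\V$ is non-zero. By Proposition~\ref{prop:max} it has a contact, and Lemma~\ref{lem:fixed} provides a block $\sigma$ with $\M_\sigma\ne0$. But $\M_\sigma$ is the kernel of $(\V/\I\V)_\sigma\to\LL_\sigma$, which vanishes by Lemma~\ref{lem:block}. Hence $\N=\I\V$.

For part (1), we apply the same lemmas to $\M=\V$, with the maximal isotropic set $S_0$ and the vector $y\in\RR S_0$ of \eqref{eq:nu}. By Proposition~\ref{prop:max} and \eqref{eq:bound}, $h_0$ is a maximum point of $u_\V$. The only roots orthogonal to both $h_0$ and $y$ are those in $\pm S_0$, and no factor of \eqref{eq:XV} involves them with $\deg_{h_0}$ equal to $0$. So $(X_\V)_{h_0}$ has a single term on which $\deg_y$ is maximal. By \eqref{eq:nu} and \eqref{eq:XV}, its exponent restricts to $\nu+\rho_\s$ on $\s$. It is regular and dominant, because $X_\V$ is skew under $W$.

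In particular, $(X_\V)_{h_0}$ does not vanish on a wall $H$ for $S_0$. By Lemma~\ref{lem:residue}, $\Res_HG_{\V,h_0}$ is then a non-zero exponential sum with exponents of norm $0$ in $\fa_+$, that is, a non-zero constant. Thus $(h_0,S_0)$ is a contact of $\V$. Taking $v=y$ in the proof of Lemma~\ref{lem:fixed} produces the exponent $\hz$ of the single term just described. As $\hz$ is regular and dominant, Lemma~\ref{lem:unique} shows that it is the weight $\hx$ of Lemma~\ref{lem:block}. Hence $\Irr(\hx)\cong\Irr_\nu$ and $\I=\I_k$. This completes the proof of Theorem~\ref{thm:ideal}. \qed

\end{document}
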